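\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathsf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\plog}{\mathrm{plog}}
\newcommand{\Pt}{P_t^\gamma}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cZ}{\mathcal Z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The maximal displacement of a random walk\\ among a Poisson system of moving traps on $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a random walk on $\Z$ conditioned, in the annealed sense, to survive up to time $t$ among a Poisson system of moving traps. Athreya, Drewitz and Sun placed its maximal displacement between the orders $t^{1/3}$ and $t^{11/24+\epsilon}$. We prove that the maximal displacement divided by $(t\ln t)^{1/3}$ converges in probability to a positive constant. The constant is given by a variational formula, and depends neither on the law of the walk nor on the killing rate. As a by-product, the diffusively rescaled path that has a non-trivial limit for immobile traps converges here to zero.
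\end{abstract}

\section{Introduction}

A particle that diffuses among Poisson traps and survives for a long time has to stay in a region which the traps leave empty. For immobile traps in dimension one this is described precisely. Schmock \cite{S90} and Sethuraman \cite{S03} showed that, for Brownian motion under the annealed conditioning, $(t^{-1/3}X_{st^{2/3}})_{s\ge0}$ converges to a mixture of Brownian taboo processes. For mobile traps, the decay of the survival probability was found in \cite{DGRS12} (see \cite{J26} for inhomogeneous intensities), and an invariance principle holds in dimensions $d\ge6$ \cite{ADS24}; a survey is given in \cite{ADS19}. In dimension one, the order of the maximal displacement of the surviving walk has remained open. We determine it here, together with the leading constant.

The model is that of \cite{ADS17}. At time $0$, each site of $\Z$ carries an independent Poisson number of traps with mean $\nu>0$. The traps move as independent copies of a continuous time random walk $Y$ with jump rate $\rho>0$ and a symmetric, irreducible jump kernel $p_Y$. (Irreducibility is also used in the proofs of \cite{ADS17}.) Let $\xi(s,x)$ be the number of traps at $x$ at time $s$. An independent walk $X$ starts at $0$, has jump rate $\kappa>0$ and a non-degenerate jump kernel $p_X$ with mean zero, and is killed at rate $\gamma\xi(s,X_s)$, where $\gamma\in(0,\infty]$. We assume throughout that
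\begin{equation}\label{expmom}
\sum_{x\in\Z}e^{\lambda_*|x|}\big(p_X(x)+p_Y(x)\big)<\infty\qquad\text{for some }\lambda_*>0 .
\end{equation}
The annealed law of $X$ given survival is
\[
\Pt(X\in\cdot)=\frac{\E\big[e^{-\gamma\int_0^t\xi(s,X_s)\,ds}\,\one_{X\in\cdot}\big]}{\E\big[e^{-\gamma\int_0^t\xi(s,X_s)\,ds}\big]} .
\]
Write $\|f\|=\|f\|_t=\sup_{s\le t}|f_s|$. The best bounds known for this model are the following.

\begin{theorem}[{\cite[Thm.~1.2]{ADS17}}]\label{thm:old}
There is $\alpha>0$ such that, for each $\epsilon>0$,
\[
\Pt\big(\alpha t^{1/3}<\|X\|_t<t^{11/24+\epsilon}\big)\to1\qquad\text{as }t\to\infty .
\]
\end{theorem}

For the analogous Brownian model, \"Oz \cite{O19} lowered the upper bound to $Ct^{5/11}$. In \cite[Remark~2]{ADS17} it is predicted that the true scale is $t^{1/3}$ up to lower order corrections, and it is conjectured that the rescaled path has the same limit as for immobile traps. We shall see that the prediction is correct and that the conjectured limit is not.

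\subsection{Main Results}

\subsubsection{Maximal displacement of $X$}

Let $\sigma^2=\rho\sum_xx^2p_Y(x)$. For a continuous $\varphi:[0,T]\to[0,1]$ define
\[
\mathcal I_T(\varphi)=\int_0^\infty x\,\E_x\Big[\omega_T^+\big(2\cdot\one_{\omega>0}-\one_{\omega>\varphi}-\one_{\omega>-\varphi}\big)\Big]\,dx ,
\]
where $\omega$ is a standard Brownian motion started at $x$, and the inequalities are required on all of $[0,T]$. Put
\begin{equation}\label{chi}
\chi=\inf\big\{\mathcal I_T(\varphi):\ T>0,\ \varphi(0)=\varphi(T)=0,\ \max\varphi=1\big\}.
\end{equation}

\begin{theorem}\label{thm:main}
We have $0<\chi<\infty$. Let
\[
h_t=\Big(\frac{\pi\sigma^2}{12\,\nu\chi}\;t\ln t\Big)^{1/3}.
\]
Then for every $\gamma\in(0,\infty]$ and every $\delta>0$,
\[
\Pt\big((1-\delta)h_t\le\|X\|_t\le(1+\delta)h_t\big)\to1\qquad\text{as }t\to\infty .
\]
\end{theorem}

\begin{remark}
The constant reflects the following balance. A peak of height $h$ near time $t/2$, with the best shape in \eqref{chi}, has probability about $\exp\{-4\nu\chi h^3/(\pi\sigma^2t)\}$, and there are $t^{1/3-o(1)}$ places for it. We do not know $\chi$ in closed form. The exponent $1/3$ at time $t/2$ also appears, for closed paths and within a quadratic approximation, in the physics paper \cite{ABB05}.
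\end{remark}

\begin{remark}
The proofs in \cite{ADS17,O19} compare with a lower bound on the survival probability, and so they detect only events that cost more than $t^{1/3}$ in the exponent. We need to resolve costs of order $\ln t$. Our main observation is that, in a Brownian version of the model, the signs of the excursions from any level form a ferromagnet whose bonds are trap trajectories.

Several ingredients come from elsewhere. The representation by the range, and the bounds on thin points and holes, are from \cite{ADS17}. The cluster representation follows Edwards and Sokal \cite{ES88}; related reflections were used for random surfaces in \cite{Sh05,CP20}. The dyadic argument for long-range order is in the tradition of \cite{D69,NS86}. Gaussian domination was applied to self-interacting paths in \cite{Se24}.
\end{remark}

\subsubsection{The initial part of the path}

\begin{theorem}\label{thm:initial}
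For every $\gamma\in(0,\infty]$,
\[
\Pt\Big(\sup_{s\le t^{2/3}\ln t}|X_s|\le t^{0.32}\Big)\to1\qquad\text{as }t\to\infty .
\]
In particular, $(t^{-1/3}X_{st^{2/3}})_{s\ge0}$ converges to zero locally uniformly, in probability.
\end{theorem}

The constants $c,C\in(0,\infty)$ may change from line to line. They may depend on the model and on fixed parameters such as $\epsilon$. The symbol $\plog$ stands for a fixed power of $\ln t$, which may also change. All estimates are for large $t$, uniformly over the stated ranges. We write $\|f\|_I=\sup_I|f|$, and $A^r$ is the set of paths within uniform distance $r$ of the set $A$.

{\bf Layout:} Section \ref{s:energy} expresses $\Pt$ through an energy and introduces a Brownian version of it. Section \ref{s:brown} proves localisation in the Brownian model, and Section \ref{s:comp} compares the two models. Theorems \ref{thm:main} and \ref{thm:initial} are proved in Sections \ref{s:main} and \ref{s:initial}.

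\section{Rewriting in terms of an energy}\label{s:energy}

We use three known facts. In the first two, $Z$ is $X$ or $Y$.
\begin{itemize}
\item[(F1)] (See \cite{LL10,Pe75}.) For $s\ge1$ we have $\P(Z_s=x)\le Cs^{-1/2}$. If $|x|\le cs$ and $x$ is in the lattice generated by the jumps, then $\P(Z_s=x)\ge cs^{-1/2}e^{-Cx^2/s}$. For $0\le x\le s$ we have $\P(\|Z\|_s\ge x)\le Ce^{-cx^2/s}$. Started from $y$, the walk $Y$ avoids $0$ up to time $s$ with probability at most $C|y|/\sqrt s$.
\item[(F2)] (\cite{KMT76}, applied at integer times.) For $s\le t$, the walk $Z$ can be coupled with a Brownian motion $Z'$ of the same variance so that $\P(\|Z-Z'\|_s\ge C\ln t+x)\le Ce^{-cx}$ for all $x\ge0$.
\item[(F3)] (\cite[Prop.~2.1 and Thm.~1.4]{ADS17}, combined by Cauchy--Schwarz.) Let $U_s$ be the sum of $e^{-\gamma L(x)}$ over the integers $x$ between the minimum and the maximum of $Y-X$ on $[0,s]$, where $L$ is the local time of $Y-X$ on $[0,s]$. Then $\E\exp\{cU_s/\ln t\}\le C$ for $s\le t$.
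\end{itemize}
Here and below, $\infty\cdot0=0$.

A \emph{scale} is a number $M=2^{-j}\sqrt t$ with $j\in\{0,1,\dots\}$. Given $M$, set
\[
N=t/M^2,\qquad \lambda=M^3/t=M/N,\qquad I_k=[(k-1)M^2,kM^2]\quad(1\le k\le N).
\]
We call $I_k$ \emph{block $k$}. For $i\le j$ let $q_{ij}=q_{ji}=(i(N+1-j))^{-1/2}$, and let $q_k=q_{kk}$. Then
\[
q_{ij}\ge 1/N,\qquad q_k\le N^{-1/2},\qquad \sum_kq_k\le C,\qquad \sum_kq_k^2\le C(\ln t)/N .
\]
A \emph{window} $J$ is a union of consecutive blocks, identified with its set of indices. It is a \emph{bulk window} if it has at most $\plog$ blocks and lies at distance at least $t/\plog$ from $0$ and $t$. The path $f\oplus g$ equals $f$ on $J$ and $g$ off $J$.

\subsection{Brownian traps}

From now on $\omega$ is a Brownian motion with variance $\sigma^2$, and $\Q=\nu\int_\R\P_y\,dy$ is the corresponding stationary and reversible measure on $C[0,t]$. For a bounded path $f$ define
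\begin{equation}\label{Psi}
\Psi(f)=\nu\,\E_0\big[\sup(\omega+f)+\sup(\omega-f)-2\sup\omega\big]
=\int\big(2\cdot\one_{\omega>0}-\one_{\omega>f}-\one_{\omega>-f}\big)\,d\Q .
\end{equation}
The second form follows by integrating over the starting point. From the first form, $\Psi$ is non-negative, even, convex, $2\nu$-Lipschitz, and unchanged by adding constants. It is also submodular, because the supremum is:
\begin{equation}\label{submod}
\Psi(f\wedge f')+\Psi(f\vee f')\le\Psi(f)+\Psi(f').
\end{equation}
In particular $\Psi(f^+)\le\Psi(f)$.

\begin{lemma}\label{lem:lip}
Suppose that all the paths below have norm $O(M)$.
\begin{itemize}
\item[(a)] $|\Psi(f)-\Psi(f')|\le C\sum_kq_k\|f-f'\|_{I_k}$.
\item[(b)] If $J$ is a window and $g,g'$ differ only on a set $S$ of blocks outside $J$, then
\[
|\Psi(f\oplus g)-\Psi(f'\oplus g)-\Psi(f\oplus g')+\Psi(f'\oplus g')|\le CM\sum_{i\in J,\,j\in S}q_{ij}|i-j|^{-3/2}.
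\]
\end{itemize}
\end{lemma}

\begin{proof}
Fix $C'$, and let $\mathcal N_i$ be the set of positive paths with $\min_{I_i}\omega\le C'M$. The values of such a path at the ends of $I_i$ are at most $C'M$ plus its oscillation on $I_i$, and this oscillation has all moments of order $M$. Brownian motion started at $x$ and killed at $0$ survives for time $s$ with probability at most $C(M+x)/\sqrt{s+M^2}$, and its transition density is at most $Cxy/s^{3/2}$. Applying these bounds outside the blocks concerned gives
\[
\Q(\mathcal N_i)\le CMq_i,\qquad \Q(\mathcal N_i\cap\mathcal N_j)\le CMq_{ij}|i-j|^{-3/2}.
\]
In the first bound, keep only the starting points for which $\min\omega\in(0,M)$. After reflection this yields, for every fixed $C'$,
\begin{equation}\label{nearmax}
\P_0\big(\max\nolimits_{I_k}\omega\ge\max\omega-C'M\big)\le Cq_k .
\end{equation}
Only blocks for which this event occurs can affect $\sup(\omega\pm f)$, which proves (a). For (b), the mixed difference of the indicators in \eqref{Psi} vanishes unless $\omega$ stays above $-CM$ and goes below $CM$ both in $J$ and in $S$. Shift by $CM$ and use the second bound.
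\end{proof}

Let $0<w\le M$, and let $U,U'$ be closed intervals of length at most $w^2$. Denote by $\cL_w(U,U')$ the set of paths such that
\begin{itemize}
\item $\omega>w$ on $[0,t]$, and $\omega\le2w$ on $U\cup U'$;
\item $\omega>4M$ at all times at distance at least $M^2$ from $U\cup U'$.
\end{itemize}

\begin{lemma}\label{lem:link}
If $U\subset I_i$ and $U'\subset I_j$, then $\Q(\cL_w(U,U'))\ge c(w/M)^6Mq_{ij}(1+|i-j|)^{-3/2}$.
\end{lemma}

\begin{proof}
Let $U$ be the earlier interval. We use that the killed transition density is of order $xy/s^{3/2}$ when $x,y=O(\sqrt s)$. Require $\omega\in[1.2w,1.8w]$ on $U\cup U'$. This contributes a factor $cw$.

Backwards from $U$, the path reaches $[5M,6M]$ in time $M^2/2$ without hitting $w$, and then stays above $4M$, with probability at least $c(w/M)i^{-1/2}$. Forwards from $U'$ we likewise get $c(w/M)(N+1-j)^{-1/2}$.

If the gap between $U$ and $U'$ is shorter than $2M^2$, the path crosses it without hitting $w$, and ends in $[1.3w,1.7w]$, with probability at least $c(w/M)^3$. Otherwise let it climb to $[5M,6M]$, travel above $4M$ to a point of $[5M,6M]$, and descend. These three steps have probabilities at least $cw/M$, $c(1+|i-j|)^{-3/2}$ and $c(w/M)^2$. Now multiply the factors.
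\end{proof}

The next identity is the basis of Section \ref{s:brown}. Let $f$ be continuous, $z\in\R$ and $W=|f-z|$. Define the \emph{contact set} $\mathcal C(\omega)=\{u:\omega_u\le W_u\}$, and let $\Omega_W=\{\omega:\omega>-W,\ \mathcal C(\omega)\ne\emptyset\}$. This set has finite $\Q$-measure. For $\omega\in\Omega_W$, we have $\omega>f-z$ exactly when $f<z$ on $\mathcal C(\omega)$, and $\omega>z-f$ exactly when $f>z$ on $\mathcal C(\omega)$. Thus \eqref{Psi} gives
\begin{equation}\label{sign}
\Psi(f)=\Psi(W)+\Q\big(\omega\in\Omega_W:\ f-z\text{ takes both signs on }\mathcal C(\omega)\big).
\end{equation}

\begin{lemma}\label{lem:sob}
If $f$ is continuous and $f_0=0$, then $\Psi(f)\ge c(\|f\|\wedge\sqrt t)^3/t$.
\end{lemma}

\begin{proof}
Let $y=\|f\|\wedge\sqrt t>0$, and choose $s$ with $|f_s|\ge y$. For $u\in\{0,s\}$ take the successive dyadic subintervals $K_0\subset K_1\subset\dots\subset[0,t]$ containing $u$, where $|K_0|\in[y^2,2y^2)$. Let $v_{-1}=f_u$ and let $v_j$ be a median of $f$ on $K_j$, with the same median on $[0,t]$ for both $u$. For one of the two $u$ and some $j\ge0$, we have $|v_j-v_{j-1}|\ge4w$, where $w$ is a scale of order $2^{-j/8}y$.

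Let $z=(v_j+v_{j-1})/2$. Then $K_j$ contains $c|K_j|/w^2$ points at mutual distance at least $w^2$ where $f\ge z+2w$, and as many where $f\le z-2w$. (For $j=0$ one point of each kind suffices.) If $u',u''$ are points of opposite kinds, all paths of $\cL_w(\{u'\},\{u''\})$, defined with $M=w$, are counted in \eqref{sign}. Each path belongs to a bounded number of these classes. Lemma \ref{lem:link} now gives
\[
\Psi(f)\ge c\,(|K_j|/w^2)^{2-3/2}\,w^3/t\ge cy^3/t.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:asym}
Let $M\le t^{0.48}$, and let $[\alpha,\beta]$ lie in a bulk window. Let $f\ge0$ be continuous and vanish off $[\alpha,\beta]$, with $0<h=\max f=O(M)$. Put $T=\sigma^2(\beta-\alpha)/h^2$ and $\varphi(s)=f(\alpha+sh^2/\sigma^2)/h$. Then
\[
\Psi(f)=\frac{2\nu h^3}{\pi\sigma^2\sqrt{\alpha(t-\beta)}}\,\mathcal I_T(\varphi)+o(\lambda).
\]
Moreover, $0<\chi<\infty$.
\end{lemma}

\begin{proof}
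Let $u_s(x)=\P_x(\omega>0\text{ on }[0,s])$. In \eqref{Psi}, the times outside $[\alpha,\beta]$ contribute the factor $u_\alpha(\omega_\alpha)u_{t-\beta}(\omega_\beta)$. For $x\ge0$ we have $u_s(x)=x\sqrt{2/(\pi\sigma^2s)}\,(1+O(x^2/s))$. By Brownian scaling, the leading terms give the stated expression. The integrand vanishes unless $\min_{[\alpha,\beta]}\omega\le h$, so the error is at most $\plog\cdot M^5/t^2=\lambda\,\plog/N$.

For the same reason $\mathcal I_T(\varphi)$ is finite. Now fix $\varphi$, take $\alpha=t/2$ and $h=M\asymp t^{0.4}$, and let $t\to\infty$. Lemma \ref{lem:sob} gives $\mathcal I_T(\varphi)\ge c$, with $c$ independent of $T$ and $\varphi$.
\end{proof}

\subsection{Lattice traps}

In this subsection $t^{1/3}\le M\le t^{0.48}$, and paths $f$ are integer valued. Let $L_I(x)$ be the local time of $Y-f$ at $x$ during $I$. Let ${\rm hull}_I$ be the set of integers between the minimum and the maximum of $Y-f$ on $I$. Integrating out the Poisson field gives
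\[
\Pt(dX)\propto e^{-H(X)}\P(dX),\qquad H(f)=\nu\sum_y\E_y\big[1-e^{-\gamma L_{[0,t]}(0)}\big].
\]
The mass of the traps that reach or cross $f$ without killing the walk is
\[
D(f)=\nu\sum_y\E_y\big[e^{-\gamma L_{[0,t]}(0)};\,0\in{\rm hull}_{[0,t]}\big].
\]
By the symmetry of $Y$,
\begin{equation}\label{HD}
H(f)+D(f)=\nu\,\E_0\big[\sup(Y+f)+\sup(Y-f)+1\big].
\end{equation}
Put
\[
d_k(f)=\E_0\sum_{x\in{\rm hull}_{I_k}}e^{-\gamma L_{I_k}(x)},\qquad e_k=Mq_k\ln^3t .
\]
The quantity $d_k(f)$ depends only on the increments of $f$ in $I_k$. We call $f$ \emph{regular} if $d_k(f)\le e_k$ for all $k$.

\begin{lemma}\label{lem:surv}
If $\|f\|=O(M)$, then $\E_y[e^{-\gamma L_{[0,s]}(0)}]\le C(M+|y|)/\sqrt{s+M^2}$ for all $y$ and $s$.
\end{lemma}

\begin{proof}
We may assume $s\ge M^2$, and we extend $f$ by zero after time $t$. For a trap started at $0$, (F1) shows that $L=L_{[0,M^2]}(0)$ has $\E L\ge cM$ and $\E L^2\le CM^2$, uniformly in $f$. By the Paley--Zygmund inequality, $\E e^{-\gamma L}\le1-c$.

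Let $\tau_0=0$, let $\tau_1$ be the first zero of $Y$, and for $j\ge1$ let $\tau_{j+1}$ be its first zero after $\tau_j+M^2$. By (F1), for all $u>0$ and $j\ge1$,
\[
\P_y(\tau_1>u)\le C|y|/\sqrt u,\qquad \P_y\big(\tau_{j+1}-\tau_j>u\,\big|\,Y_{[0,\tau_j]}\big)\le CM/\sqrt u .
\]
Consider the first $j\ge0$ with $\tau_{j+1}-\tau_j>s/(2(j+1)^2)$. It satisfies $\tau_j\le s$. Decomposing according to this $j$ bounds the expectation by
\[
C|y|/\sqrt s+\sum_{j\ge1}(1-c)^{j-1}\,CjM/\sqrt s.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:H}
Suppose that all the paths below have norm $O(M)$.
\begin{itemize}
\item[(a)] If $f=f'$ off $I_k\cup I_{k+1}$, then $|H(f)-H(f')|\le CMq_k$.
\item[(b)] There is a number $H_0=H_0(t)$ such that $H(f)\le H_0+\Psi(f)+C\ln t$. If $f$ is regular, then also $H(f)\ge H_0+\Psi(f)-C\lambda\ln^6t$.
\item[(c)] Let $J$ be a bulk window and fix $g$ off $J$. There is a number $H_0(g)$ such that, whenever $\|f\oplus g\|\le3M$,
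\[
H(f\oplus g)\le H_0(g)+\Psi(f\oplus g)+o(\lambda).
\]
If $f\oplus g$ is regular, this holds with equality.
\end{itemize}
\end{lemma}

\begin{proof}
Counting measure is reversible for $Y$. We may therefore sum over the position of the trap at the start of a given block, and apply Lemma \ref{lem:surv} both backwards and forwards in time. Let $Y^*$ be the oscillation of $Y$ on the block or blocks considered.

(a) Only traps that visit $[-CM,CM]$ during $I_k\cup I_{k+1}$ contribute to the difference. Their positions at the two ends are $O(M+Y^*)$. So the difference is at most $Cq_kM^{-2}\E(M+Y^*)^3\le CMq_k$.

(b) By (F2), the right side of \eqref{HD} equals $H_0+\Psi(f)+O(\ln t)$. It remains to bound $D(f)\ge0$. A trap counted in $D(f)$ has $0\in{\rm hull}_{I_k}$ for some $k$. The event $Y^*>M\ln t$ contributes at most $t^{-10}$ for each $k$. Off this event, the factors from the times before and after $I_k$ are at most $Ck^{-1/2}\ln t$ and $C(N+1-k)^{-1/2}\ln t$. So block $k$ contributes at most
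\begin{equation}\label{Dk}
C(\ln t)^2q_kd_k(f)+t^{-10}.
\end{equation}
For regular $f$ the sum over $k$ is at most $C\lambda\ln^6t$.

(c) Couple $Y$ and $\omega$ by (F2), so that $\|Y-\omega\|\le\ln^2t$ except with probability $t^{-10}$. On this event, the difference
\[
\sup(Y\pm f\oplus g)-\sup(Y\pm0\oplus g)
\]
is within $2\ln^2t$ of the same difference with $\omega$ in place of $Y$. Both vanish unless $\max_J\omega\ge\max\omega-7M$, which has probability at most $\plog/N$ by \eqref{nearmax}. Hence $H+D-\Psi$ at $f\oplus g$ is within $o(1)$ of its value at $0\oplus g$.

Write $D=D_J+D'$, where $D_J\ge0$ counts the traps that visit $[-3M,3M]$ during $J$. The term $D'$ does not depend on $f$. It remains to show $D_J=o(\lambda)$ for regular paths, and we again decompose according to $k$.

By \eqref{Dk}, the blocks within $\sqrt N$ blocks of $J$ contribute at most $\lambda\,\plog\,N^{-1/2}$. Suppose that $I_k$ is more than $\sqrt N$ blocks before $J$. Apply Lemma \ref{lem:surv} once between $I_k$ and $J$, and once more from the first visit to $[-3M,3M]$ in $J$ until time $t$. The factor from the times after $I_k$ is then at most $\plog\,N^{-1/4}N^{-1/2}$, which improves the first term of \eqref{Dk} by the factor $\plog\,N^{-1/4}$. Blocks after $J$ are handled by time reversal. Altogether $D_J\le\lambda\,\plog\,N^{-1/4}$.
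\end{proof}

Let $B$ denote a Brownian motion with the same variance $\sigma_X^2$ as $X$.

\begin{lemma}\label{lem:resample}
Let $(Z,V)$ be $(X,H)$ or $(B,\Psi)$, and let $P_V\propto e^{-V(Z)}\P$. Let $(\cF_k)$ be a filtration such that $Z$ up to time $kM^2$ is $\cF_k$-measurable and its later increments are independent of $\cF_k$. If $E\in\cF_k$ and $\P(E\mid\cF_{k-1})\le p$, then
\[
P_V(E,\ \|Z\|\le M)\le Ce^{CMq_k}p .
\]
\end{lemma}

\begin{proof}
Condition on $\cF_{k-1}$ and, if $k<N$, on $Z$ from time $(k+1)M^2$ onwards. We may assume that these parts of the path are bounded by $M$. By (F1) or its Gaussian analogue, the conditional $\P$-probability of $E$ is at most $Cp$. For a large constant $C'$, the conditional probability of $\{\|Z\|\le C'M\}$ is at least $1/2$. On the latter event $V$ varies by at most $CMq_k$, by Lemma \ref{lem:H}(a) or Lemma \ref{lem:lip}(a).
\end{proof}

Let $\cR=\{\|X\|\le M,\ X\text{ is regular}\}$. By (F3) and Jensen's inequality, $\P(d_k(X)>e_k)\le C\exp\{-cMq_k\ln^2t\}$. Since $Mq_k\ge1$, Lemma \ref{lem:resample} gives
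\begin{equation}\label{reg}
\Pt(\|X\|\le M,\ \cR^c)\le t^{-10}.
\end{equation}

\section{Localisation in the Brownian model}\label{s:brown}

We consider two kinds of Gaussian reference law $\P$. For $J=[0,t]$, let $B$ be Brownian motion started at $0$. For an interval $J\subset(0,t)$, let $B$ be a Brownian bridge from $0$ to $0$ on $J$, extended by zero. In both cases put $\mu_J(dB)\propto e^{-\Psi(B)}\P(dB)$, and write $\mu=\mu_{[0,t]}$.

Block $k$ is \emph{$a$-high} for a path $f$ if $\sup_{I_k}f\ge a$. It is \emph{$(n,a)$-crowded} if at least $n^3$ of the blocks $j$ with $|j-k|\le n^{24}$ are $a$-high.

\begin{proposition}\label{prop:brown}
Fix $\epsilon>0$. Let $M$ be a scale in $[\epsilon(t\ln t)^{1/3},t^{0.48}]$, let $a=\epsilon M$, and let $n$ be an integer in $[(\ln t)^{1/50},(\ln t)^{60}]$. Then the following hold for all $J$ and $k$.
\begin{itemize}
\item[(a)] $\mu_J(\|B\|\le2M,\ k\text{ is $a$-high})\le e^{-\sqrt\lambda}$.
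\item[(b)] If $k\notin[N/n,N-N/n]$, this probability is at most $\exp\{-\lambda n^{1/5}\}$.
\item[(c)] $\mu_J(\|B\|\le2M,\ k\text{ is $(n,a)$-crowded})\le\exp\{-\lambda n^{1/5}\}$.
\item[(d)] $\mu_J(\|B\|\le M)\ge1/2$ if $J$ is a bulk window, and also if $J=[0,t]$ and $M\ge t^{1/3}\ln t$.
\end{itemize}
\end{proposition}

\subsection{A random-cluster representation}

Fix a level $z$ with $0<|z|\le2M$, and let $W=|B-z|$. The components of $\{W>0\}$ are called \emph{excursions}. Under $\P$ and given $W$, the signs of $B-z$ on the excursions are independent and fair, with one exception: an excursion containing time $0$ or a time outside $J$ has the sign of $-z$.

Given $B$, let $\Xi$ be a Poisson process whose intensity is $\Q$ restricted to those $\omega\in\Omega_W$ for which $B-z$ has constant sign on $\mathcal C(\omega)$. We keep the symbol $\mu_J$ for the joint law. Each contact set is a compact subset of $\{W>0\}$, so it meets finitely many excursions. For each $\omega\in\Xi$ we connect these excursions, and we also connect the excursions whose sign is prescribed. The sign of $B-z$ is constant on each resulting \emph{cluster}.

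By \eqref{sign}, the weight $e^{-\Psi(B)}$ cancels the normalisation of the restricted Poisson law, up to a function of $W$. So, given $W$, the signs and $\Xi$ can be obtained as follows: take reference signs and an independent Poisson process with intensity $\Q|_{\Omega_W}$, and condition the sign to be constant on each cluster. Summing out the signs, $\Xi$ has this Poisson law reweighted by a factor that is halved whenever two clusters merge.

Consequently, let $\cL\subset\Omega_W$ be determined by $W$, and suppose that the contact sets of its paths meet altogether at most $p+1$ clusters of $\Xi\setminus\cL$. Then
\begin{equation}\label{FK}
\mu_J(\Xi\cap\cL=\emptyset\mid W,\ \Xi\setminus\cL)\le\big(1+2^{-p}(e^{\Q(\cL)}-1)\big)^{-1}.
\end{equation}
The right side is at most $2^pe^{-\Q(\cL)}$. For $p=1$ it is at most $e^{-\Q(\cL)/2}$.

A single trap may touch many excursions, so we first connect the excursions locally. Let $0<w\le M/2$. Write $I_i^+$ and $I_i^{++}$ for the union of the blocks $j$ with $|j-i|\le1$ and $|j-i|\le2$, respectively. Cut each block into at most $CM^2/w^2$ closed \emph{cells} of length at most $w^2$. Block $i$ is \emph{glued} if $\Xi$ meets $\cL_w(U,U')$ for all cells $U,U'\subset I_i^+$ that each contain a point with $W\ge2w$. In that case all points of $I_i^+$ with $W\ge2w$ belong to one cluster.

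\begin{lemma}\label{lem:glue}
If the indices in $S$ are at mutual distance at least $6$, then
\[
\mu_J(\|W\|\le4M,\ \text{no $i\in S$ is glued})\le\prod_{i\in S}\exp\big\{CM^2/w^2-c(w/M)^6Mq_i\big\}.
\]
\end{lemma}

\begin{proof}
Let $p_i$ be the number of excursions that contain a point of $I_i^{++}$ with $W>w$. If $\|W\|\le4M$, the classes used to glue block $i$ touch only these excursions. Classes belonging to different $i\in S$ are disjoint. We take a union bound over one pair of cells for each $i$, and apply \eqref{FK} and Lemma \ref{lem:link}. Given $W$, the probability is then at most
\[
\prod_{i\in S}C(M/w)^4\,2^{p_i}\exp\{-c(w/M)^6Mq_i\}.
\]

To average over $W$, let $\mathcal V_i=\sup\sum_l(|B_{s_{l+1}}-B_{s_l}|-w/2)^+$, the supremum being over finite increasing sequences in $I_i^{++}$. This is a convex function of $B$, and $\mathcal V_i\ge(p_i-1)w/2$. So $2^{p_i}\le2e^{2\mathcal V_i/w}$.

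Harg\'e's inequality \cite{H04} says that tilting a centred Gaussian measure by an even log-concave density cannot increase the expectation of a convex function. It applies to $\mu_J$ by polygonal approximation. By Jensen's inequality, we may also replace the bridge by Brownian motion on $[0,t]$. It therefore suffices to bound $\E\prod_ie^{2\mathcal V_i/w}$ for Brownian motion, where the factors are independent.

Let $n_i$ be the number of successive displacements by $w/8$ completed in $I_i^{++}$. Over a time interval containing $p$ of the completion times, the increment of $B$ is at most $(p+2)w/8$ in absolute value. Hence $\mathcal V_i\le n_iw/8$. If $\tau$ is the duration of one displacement, then $\E e^{-C\tau/w^2}\le e^{-1}$ for large $C$. This gives $\P(n_i\ge p)\le e^{CM^2/w^2-p}$, and so $\E e^{2\mathcal V_i/w}\le e^{CM^2/w^2}$.
\end{proof}

\subsection{Long-range percolation}

\begin{lemma}\label{lem:perc}
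Let $A\subset\{1,\dots,m\}$. Join distinct $i,j\in A$ independently, with probability at least $1-\exp\{-\Lambda|i-j|^{-3/2}\}$. If $\Lambda$ exceeds an absolute constant, then with probability at least $1-e^{-c\Lambda\sqrt m}$ some component contains all but at most $m/8$ points of $A$.
\end{lemma}

\begin{proof}
Embed $\{1,\dots,m\}$ in a dyadic interval of size at most $2m$. For a dyadic subinterval $K$, let $\zeta_K$ be the size of the largest component formed by the edges inside $K$. If $K$ has halves $K',K''$, put $\Delta_K=(\zeta_{K'}+\zeta_{K''}-\zeta_K)^+$. The number of points of $A$ outside the largest component is at most $\sum_K\Delta_K$.

Reveal the edges interval by interval, in order of increasing size. If $\Delta_K\ge x>0$, then the largest components of $K'$ and $K''$ both have size at least $x$, and no edge joins them. So, given the edges revealed earlier,
\[
\P(\Delta_K\ge x)\le e^{-x^2/s_K^2},\qquad s_K=|K|^{3/4}\Lambda^{-1/2}.
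\]
It follows that $\E e^{\theta\Delta_K}\le\exp\{2\theta s_K+\theta^2s_K^2\}$ for $\theta>0$, under the same conditioning. Now $\sum s_K\le Cm\Lambda^{-1/2}$ and $\sum s_K^2\le Cm^{3/2}/\Lambda$. The exponential Markov inequality with $\theta=c\Lambda/\sqrt m$ finishes the proof.
\end{proof}

For the rest of this section, $M$ is as in Proposition \ref{prop:brown} and
\[
w=M/(\ln\ln t)^2 .
\]
Thus $(w/M)^8\lambda\to\infty$.

A \emph{comb} is an arithmetic progression of block indices with step $6$. A \emph{pair} consists of two combs $K,K'$ at distance at least $6$, with sizes $m\le m'\le C_0m^{3/2}$ and with ${\rm diam}(K\cup K')\le C_0m'$. Here $C_0$ is a large absolute constant. The \emph{strength} of the pair is
\[
s=(w/M)^6M\,m^{1/4}\min_{i,j\in K\cup K'}q_{ij}.
\]
The pair is \emph{split at $z$} if at least half of the blocks of one comb contain a point with $B\ge z+4w$, and at least half of the blocks of the other contain a point with $B\le z-4w$.

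\begin{lemma}\label{lem:pairs}
Let $0<|z|\le2M$. For any pairs at mutual distance at least $6$, with strengths $s_1,\dots,s_p$,
\[
\mu_J(\|B\|\le2M,\ \text{all the pairs are split at }z)\le e^{-c(s_1+\dots+s_p)}.
\]
\end{lemma}

\begin{proof}
We work on $\{\|W\|\le4M\}$. Call block $i$ \emph{marked} if it contains a time with $W\ge4w$, and let $u_i$ be the first such time. Condition on $W$ and on the paths of $\Xi$ with $\min\omega\le2w$. This determines which blocks are marked and which are glued.

Join two marked glued blocks $i,j$ of the same pair if $\Xi$ meets $\cL_{2w}(\{u_i\},\{u_j\})$. These classes are disjoint from each other and from the paths on which we conditioned. The contact sets of such a class contain $u_i$ and $u_j$, and lie in $\{W>2w\}\cap(I_i^+\cup I_j^+)$. They therefore meet at most two clusters. By \eqref{FK} with $p=1$ and Lemma \ref{lem:link}, the edges dominate independent edges with probabilities $1-\exp\{-\Lambda|i-j|^{-3/2}\}$, where $\Lambda=cs/m^{1/4}\to\infty$ for a pair of strength $s$.

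If a pair is split, then at least half of each comb is marked, and one of the following events occurs.
\begin{itemize}
\item[(i)] More than an eighth of one of the combs is not glued.
\item[(ii)] Event (i) fails, and no component contains all but at most $m/8$ of the marked glued blocks of $K$ and all but at most $m'/8$ of those of $K'$.
\end{itemize}
Indeed, otherwise one component would contain a block where $B\ge z+4w$ somewhere and a block where $B\le z-4w$ somewhere. The two points would be in one cluster, which is impossible.

Consider independent edges, and suppose that half of each comb is marked and (i) fails. By Lemma \ref{lem:perc}, the edges within each comb give a component of the required size, except with probability $2e^{-c\Lambda\sqrt m}$. These two components have at least $m/4$ and $m'/4$ elements. They fail to be joined with probability at most
\[
\exp\{-c\Lambda mm'/(m')^{3/2}\}\le e^{-cs}.
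\]
Since (ii) is a decreasing event, the conditional probability that it occurs for a given set of pairs is at most the product of the bounds $3e^{-cs}$.

For (i), specify the comb and its unglued blocks, and apply Lemma \ref{lem:glue}. A comb of size $m''\ge m$ has $2^{m''}$ subsets, and more than $m''/8$ unglued blocks give a factor $e^{-c\Lambda m''}$. So the probability that (i) occurs for a given set of pairs is at most the product of the bounds $e^{-cs}$. Finally, sum over the $2^p$ ways of assigning (i) or (ii) to the pairs.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:brown}]
Choose integers $1=m_1<\dots<m_{l_*}=\lfloor N/100\rfloor$ with $2m_l\le m_{l+1}\le Cm_l^{3/2}$ and $l_*\le C\ln\ln t$. Put $K_0(k)=\{k\}$ and
\[
K_l(k)=\{k\pm6j:\ m_l\le j<2m_l\},
\]
with the sign pointing towards $N/2$. Choose a comb $K_*$ of size $m_{l_*}$ at distance at least $6$ from both $K_{l_*}(k)$ and $K_{l_*}(1)$. The \emph{chain of $k$} is
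\[
K_0(k),\ \dots,\ K_{l_*}(k),\ K_*,\ K_{l_*}(1),\ \dots,\ K_0(1).
\]
Any two consecutive combs in it form a pair.

Assign to the last comb the value $B_0=0$. Assign to every other comb a median of the maxima of $B$ on its blocks. Suppose that $\|B\|\le2M$ and that $k$ is $a$-high. Since $wl_*=o(M)$, two consecutive values differ by at least $9w$. The corresponding pair is split at some $z\in w(\Z+\frac12)$ with $|z|\le2M$. There are at most $C(\ln\ln t)^2$ such levels, and every pair has strength at least $\lambda(\ln\ln t)^{-12}$. Lemma \ref{lem:pairs} and a union bound give (a).

Call a pair \emph{strong} if both of its combs have at least $n$ elements, or if it lies within distance $2N/n$ of $1$ or $N$. A strong pair has strength at least $c\lambda n^{1/4}(\ln\ln t)^{-12}$. Any other pair in the chain of $k$ lies within distance $Cn^{3/2}$ of $k$. For $k$ as in (b), all the pairs are strong, and (b) follows.

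For (c), the probability that $\|B\|\le2M$ and that some strong pair in the chain of some $j$ with $|j-k|\le n^{24}$ is split at one of the levels is at most $\frac12\exp\{-\lambda n^{1/5}\}$. Suppose that no such pair is split and that $k$ is crowded. Choose $n$ high blocks at mutual distance at least $n^2$. Each has a split pair within distance $Cn^{3/2}$. At least $n'=\lceil\sqrt n\rceil$ of these pairs are split at the same level. There are at most $(\plog)^{n'}$ choices of the pairs and the level. By Lemma \ref{lem:pairs}, each choice has probability at most $\exp\{-c\lambda n'(\ln\ln t)^{-12}\}$. Since $\lambda\ge c\ln t$, this proves (c).

For (d), restricting to $\|B\|\le t^{1/3}$ shows that $\E e^{-\Psi(B)}\ge e^{-Ct^{1/3}}$. Lemma \ref{lem:sob} then gives $\mu_J(\|B\|>t^{0.46})\to0$. For a scale $M'\in[M,t^{0.46}]$, part (a) and symmetry give
\[
\mu_J(M'<\|B\|\le2M')\le C\big(1+|J|/M'^2\big)\exp\{-(M'^3/t)^{1/2}\}.
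\]
In both cases of (d), the sum over $M'$ tends to zero.
\end{proof}

\section{Comparison with the Brownian model}\label{s:comp}

We compare the two models in two ways. The global comparison loses more than any power of $t$, but this suffices to transfer parts (b) and (c) of Proposition \ref{prop:brown}. The local comparison is accurate enough to preserve the constant.

\subsection{Global comparison}

\begin{proposition}\label{prop:global}
Let $M$ be a scale in $[t^{1/3}\ln t,\,t^{0.48}]$, and let $r=M^2t^{-1/2}\ln^4t$. For every measurable set $A$ of paths,
\[
\Pt(X\in A,\ \|X\|\le M)\le e^{\lambda\ln^7t}\,\mu(B\in A^r)+t^{-9}.
\]
\end{proposition}

\begin{proof}
Let $(X^k,B^k)_{k\le N}$ be independent pairs of a walk and a Brownian motion on $[0,M^2]$, coupled as in (F2). Let $\cF_k$ be generated by the first $k$ pairs. Put $\eta_k=\|X^k-B^k\|_{M^2}$, $\delta_k=X^k_{M^2}-B^k_{M^2}$, and $\eta_0=\delta_0=e_0=0$.

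Let $X$ be the concatenation of the paths $X^k$. Let $B$ be the concatenation of the paths $u\mapsto B^k_u+\delta_{k-1}u/M^2$, so that each discrepancy is corrected during the next block. Then $\|X-B\|_{I_k}\le\eta_{k-1}+\eta_k$. By the Cameron--Martin formula, $B$ is a Brownian motion under $\widetilde\P=\mathcal D\,\P$, where
\[
\mathcal D=\prod_k\exp\Big\{-\frac{2\delta_{k-1}B^k_{M^2}+\delta_{k-1}^2}{2\sigma_X^2M^2}\Big\}.
\]

Let $G=\{\eta_k\le e_k\text{ for all }k\}$. On $G$ we have $\|X-B\|\le r=o(M)$. If in addition $\|X\|\le M$ or $\|B\|\le M$, then by Lemma \ref{lem:lip}(a),
\begin{equation}\label{onG}
|\Psi(X)-\Psi(B)|\le C\sum_kq_ke_k\le C\lambda\ln^4t,\qquad |\ln\mathcal D|\le C\sum_ke_k/M\le C\ln^3t .
\end{equation}

By (F2), $\P(\eta_k>e_k\mid\cF_{k-1})\le e^{-ce_k}$. Extend $\Pt$ to the present space by using the weight $e^{-H(X)}$. Lemma \ref{lem:resample} gives $\Pt(G^c,\|X\|\le M)\le t^{-10}$.

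By Cauchy--Schwarz, we also have
\[
\widetilde\P(\eta_{k-1}\le e_{k-1},\ \eta_k>e_k\mid\cF_{k-1})\le Ce^{-ce_k}.
\]
Extend $\mu$ by weighting $\widetilde\P$ with $e^{-\Psi(B)}$. Lemma \ref{lem:resample} and Proposition \ref{prop:brown}(d) give $\mu(G,\|B\|\le M)\ge1/3$.

Now Lemma \ref{lem:H}(b) and \eqref{onG} yield
\begin{align*}
\E[e^{-H(X)};\,X\in A,\ \cR,\ G]&\le e^{-H_0+C\lambda\ln^6t}\;\widetilde\E[e^{-\Psi(B)};\,B\in A^r],\\
\E[e^{-H(X)}]&\ge e^{-H_0-C\lambda\ln^4t}\;\widetilde\E[e^{-\Psi(B)};\,G,\ \|B\|\le M]\ge\tfrac13e^{-H_0-C\lambda\ln^4t}\;\widetilde\E[e^{-\Psi(B)}].
\end{align*}
Divide the first bound by the second, and use \eqref{reg}.
\end{proof}

\subsection{Local comparison}

In this subsection $\epsilon>0$ is fixed, $M\in[\epsilon(t\ln t)^{1/3},t^{0.47}]$ is a scale, and $J$ is a bulk window. Let $x,y\in[-M,M]$ belong to the lattice generated by the jumps of $X$. Write $\P^X_{x,y}$ and $\P^B_{x,y}$ for the laws of the bridges of $X$ and $B$ from $x$ to $y$ on $J$.

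\begin{lemma}\label{lem:bridge}
Let $\Gamma\ge\ln^2t$ be a fixed power of $\ln t$, and let $r=M/\Gamma$. For every measurable $A$,
\[
\P^X_{x,y}(A)\le e^{o(\lambda)}\,\P^B_{x,y}(A^r)+e^{-\lambda\Gamma}.
\]
The same holds with $X$ and $B$ exchanged.
\end{lemma}

\begin{proof}
Translate $J$ to $[0,\ell]$, and put $\tau=M^2/(\lambda\Gamma^5)$, $s=\ell-\tau$ and $\eta=\lambda\Gamma^2$. Since $\lambda/M=1/N$ and $\lambda\ge c\ln t$,
\[
\eta+\sqrt\tau=o(r),\qquad r\le\tau,\qquad \eta^2/\tau=o(\lambda),\qquad \ell/\tau=e^{o(\lambda)}.
\]
Start $X$ and $B$ at $x$, couple them on $[0,s]$ by (F2), and continue them independently. Write $B_u=b_u+(B_\ell-y)u/\ell$, where $b$ has law $\P^B_{x,y}$ and is independent of $B_\ell$.

Consider the event that the coupling error exceeds $\eta$, and the events that $X$, $B$ or $b$ oscillates by more than $r/10$ on $[s,\ell]$. Each has probability at most $e^{-3\lambda\Gamma}$, and we discard them. Recall also that $\P_x(X_\ell=y)\asymp\ell^{-1/2}$.

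If $X\in A$ and $X_\ell=y$, then the walk stopped at time $s$ lies in $A^{r/10}$, and $|X_s-y|\le r/10$. These two conditions imply $b\in A^r$. Given the path up to time $s$, the event $X_\ell=y$ has probability at most $C\tau^{-1/2}$. This gives the first inequality, with the factor $C\sqrt{\ell/\tau}$.

Conversely, let $b\in A$. The event $|B_s-y|\le\sqrt\tau$ asks that $B_\ell-y$ lie in a certain subinterval of $[-r/4,r/4]$ of length at least $2\sqrt\tau$. So its probability given $b$ is at least $c\sqrt{\tau/\ell}$. On this event $|X_s-y|\le\sqrt\tau+\eta$. By (F1), $X_\ell=y$ then has conditional probability at least $\tau^{-1/2}e^{-o(\lambda)}$. When all this happens, $X\in A^r$. This gives the second inequality.
\end{proof}

Let $g$ denote the values of $X$ off the interior of $J$. Put
\[
q_J=\max_{k\in J}q_k,\qquad \theta_J(g,a)=\sum_{i\in J}\ \sum_{j\notin J:\ j\text{ is $a$-high for }g}|i-j|^{-3/2},\qquad \bar\mu_J=\mu_J(\,\cdot\mid\|B\|\le2M).
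\]
The next result replaces the path outside $J$ by a constant.

\begin{proposition}\label{prop:local}
Let $\|g\|\le M$ and $a\in[\epsilon M,M]$. Let $A$ be an increasing, uniformly closed set of paths on $J$.
\begin{itemize}
\item[(a)] If $\theta=\theta_J(g,a)<1$, then
\[
\Pt(X\in A,\ \cR\mid g)\le e^{C\theta Mq_J+o(\lambda)}\,\bar\mu_J(B+2a\in A)+t^{-10}.
\]
\item[(b)] If $\theta=\theta_J(-g,a)<1$, then
\[
\Pt(X\in A\mid g)\ge e^{-C\theta Mq_J-o(\lambda)}\big(\bar\mu_J(B-2a\in A)-t^{-10}\big)\,\Pt(\cR\mid g).
\]
\end{itemize}
\end{proposition}

\begin{proof}
Let $x,y$ be the values of $g$ at the ends of $J$, and let $V(f)=\Psi(f\oplus g)-\Psi(0\oplus g)$. By Lemma \ref{lem:lip}(a), there is $\Lambda_0\le\lambda\,\plog$ such that $|V(f)-V(f')|\le\Lambda_0\|f-f'\|/M$ on paths of norm at most $3M$. For $Z\in\{X,B\}$ define
\[
\cZ^Z(A,v)=\E^Z_{x,y}\big[e^{-V(Z)};\ Z\in A,\ \|Z\|\le v\big],
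\]
and omit $A$ when it is the whole space.

Choose $\Gamma$ so large that $\Lambda_0+Mq_J=o(\lambda\Gamma)$ and $\cZ^B(2M)\ge e^{-\lambda\Gamma/10}$. This is possible because the bridge stays in $[-2M,2M]$ with probability at least $e^{-C|J|/M^2}$. Apply Lemma \ref{lem:bridge} to the level sets of the integrand, normalised by $e^{-3\Lambda_0}$. For $v\le2M$ and any $A$ we get
\[
\cZ^X(A,v)\le e^{o(\lambda)}\cZ^B(A^r,v+r)+e^{-\lambda\Gamma/2},
\]
and the same with $X$ and $B$ exchanged.

Let $\pi_g$ be the law $\P^B_{x,y}$, weighted by $e^{-V}$ and conditioned on $\|B\|\le2M$. Since $A$ is increasing, Lemma \ref{lem:H}(c) and these inequalities give
\begin{align}
\Pt(X\in A,\cR\mid g)&\le e^{o(\lambda)}\frac{\cZ^X(A,M)}{\cZ^X(3M)}\le e^{o(\lambda)}\pi_g(B+r\in A)+e^{-\lambda\Gamma/4},\label{loc1}\\
\frac{\Pt(X\in A\mid g)}{\Pt(\cR\mid g)}&\ge e^{-o(\lambda)}\frac{\cZ^X(A,3M)}{\cZ^X(M)}\ge e^{-o(\lambda)}\big(\pi_g(B-r\in A)-e^{-\lambda\Gamma/4}\big).\label{loc2}
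\end{align}
(If $\Pt(\cR\mid g)=0$, part (b) is trivial.)

We now prove (a). As $\theta<1$, the two blocks next to $J$ are not $a$-high, so $x,y\le a$. The paths $g$ and $g\wedge a$ differ only on $a$-high blocks, and we apply Lemma \ref{lem:lip}(b) to them. We have $q_{ij}\le Cq_J$ as long as $j$ is at least half as far from each end of $[0,t]$ as $J$ is. The remaining $j$ contribute at most $\plog\,N^{-3/2}$ to the sum in that lemma. Hence
\[
\big|\ln(d\pi_g/d\pi_{g\wedge a})\big|\le C\theta Mq_J+o(\lambda).
\]

Next we use the Holley--Preston inequality \cite{Pr74}. It states that if two probability densities on $\R^n$ satisfy $\rho_1(f\wedge f')\rho_2(f\vee f')\ge\rho_1(f)\rho_2(f')$ for all $f,f'$, then $\rho_1$ is stochastically smaller than $\rho_2$. We compare $\pi_{g\wedge a}$ with the law of $a+B$ under $\bar\mu_J$. The latter is the bridge from $a$ to $a$, weighted by $e^{-\Psi(\cdot\oplus a)}$ and confined to $[a-2M,a+2M]$.

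Replace paths on $J$ by step functions on a grid. The condition then holds for three reasons: the Gaussian kernel is log-supermodular; $\Psi$ satisfies \eqref{submod}; and the end points, the outside paths and the confining intervals are all ordered. Refining the grid shows that $\pi_{g\wedge a}$ is stochastically smaller than the law of $a+B$. Since $r\le a$, part (a) follows from \eqref{loc1}.

Part (b) follows in the same way from \eqref{loc2}, comparing $\pi_{g\vee(-a)}$ from below with the law of $B-a$ under $\bar\mu_J$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{s:main}

We showed $0<\chi<\infty$ in Lemma \ref{lem:asym}. By the definition of $h_t$,
\begin{equation}\label{ht}
\exp\Big\{-\frac{4\nu\chi}{\pi\sigma^2}\,\frac{h^3}{t}\Big\}=t^{-(h/h_t)^3/3}.
\end{equation}
The walk $-X$ satisfies the same assumptions as $X$, and $H$ is even. So every estimate below also holds for $-X$.

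\subsection{The probability of a peak}

\begin{proposition}\label{prop:peak}
Fix $\epsilon\in(0,1)$. For all scales $M\in[\epsilon(t\ln t)^{1/3},t^{0.47}]$, all $h\in[\epsilon M,M]$ and all $k$,
\[
\Pt\big(\|X\|\le M,\ k\text{ is $h$-high}\big)\le t^{-(1-\epsilon)(h/h_t)^3/3}+t^{-8}.
\]
\end{proposition}

\begin{proof}
Let $a=\epsilon^2M/100$, $n_1=\lfloor(\ln t)^{60}\rfloor$ and $n_2=\lceil(\ln t)^{1/50}\rceil$. Let $J_m$ be the window $\{j:|j-k|\le m\}$. For $n\in\{n_1,n_2\}$ and any level $a'$, we shall use the following implication:
\begin{equation}\label{cut}
k\text{ is not $(n,a')$-crowded}\quad\Longrightarrow\quad\theta_{J_m}(X,a')\le Cn^{-1/2}\ \text{ for some }m\in[n^{11},2n^{11}].
\end{equation}
To see this, note that fewer than $n^3$ high blocks lie within distance $n^{24}$ of $k$. So we can choose $m$ such that none of them is within distance $n^7$ of an end of $J_m$. They contribute at most $Cn^3n^{-7/2}$ to $\theta_{J_m}$. The blocks beyond distance $n^{24}$ contribute at most $Cn^{11}n^{-12}$.

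\emph{Step 1.} Apply Proposition \ref{prop:global} at the scale $\bar M\in[M\ln t,2M\ln t)$. Its factor is at most $\exp\{8\lambda\ln^{10}t\}$, and its radius $r$ is $o(M)$. Combine it with Proposition \ref{prop:brown}(b,c) at scale $M$, with level $a/2$ and $n=n_1$, for which $n_1^{1/5}\sim\ln^{12}t$. Part (b) proves the present proposition when $k\notin[N/n_1,N-N/n_1]$. Part (c) gives
\begin{equation}\label{step1}
\Pt\big(\|X\|\le M,\ k\text{ is $(n_1,a)$-crowded}\big)\le2t^{-9}.
\end{equation}
From now on $k\in[N/n_1,N-N/n_1]$. All the windows $J$ that we use are then bulk windows, and $Mq_J\le C\lambda\sqrt{n_1}$.

\emph{Step 2.} Let $J=J_m$ with $m\in[n_1^{11},2n_1^{11}]$, and let $A$ be the event that $k$ is $(n_2,3a)$-crowded. This is an increasing event of the path on $J$. If $\theta_J(g,a)\le Cn_1^{-1/2}$, then Propositions \ref{prop:local}(a) and \ref{prop:brown}(c,d) give
\[
\Pt(A,\ \cR\mid g)\le2\exp\{C\lambda-\lambda n_2^{1/5}\}+t^{-10}\le2t^{-10}.
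\]
Sum over $m$, and use \eqref{reg}, \eqref{cut} and \eqref{step1}. We obtain
\begin{equation}\label{step2}
\Pt\big(\|X\|\le M,\ k\text{ is $(n_2,3a)$-crowded}\big)\le3t^{-9}.
\end{equation}

\emph{Step 3.} Now let $J=J_m=[\alpha,\beta]$ with $m\in[n_2^{11},2n_2^{11}]$. This window has at most $(\ln t)^{1/4}$ blocks. If $\theta_J(g,3a)\le Cn_2^{-1/2}$, then Proposition \ref{prop:local}(a) gives
\[
\Pt(k\text{ is $h$-high},\ \cR\mid g)\le e^{o(Mq_J)}\,\bar\mu_J(\max B\ge h-6a)+t^{-10}.
\]
We bound the normalising constant of $\bar\mu_J$ from below by restricting to $\|B\|\le t^{1/3}$. By the small ball estimate for the bridge and Lemma \ref{lem:lip}(a), it is at least
\[
\exp\Big\{-C|J|t^{-2/3}-Ct^{1/3}\sum_{j\in J}q_j\Big\}\ge\exp\big\{-C(\ln t)^{1/4}\lambda^{-1/3}Mq_J\big\}=e^{-o(Mq_J)} .
\]
On the event $\{\max B\ge h-6a,\ \|B\|\le2M\}$, Lemma \ref{lem:asym} gives
\[
\Psi(B)\ge\Psi(B^+)\ge\frac{2\nu\chi\,(h-6a)^3}{\pi\sigma^2\sqrt{\alpha(t-\beta)}}-o(\lambda).
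\]
The main term is at least $cMq_J$, so it absorbs all the errors. Moreover $\sqrt{\alpha(t-\beta)}\le t/2$ and $(h-6a)^3\ge(1-\epsilon/2)h^3$. Summing over $m$ costs a factor $\plog=e^{o(\lambda)}$. The proposition now follows from \eqref{reg}, \eqref{cut}, \eqref{step2} and \eqref{ht}.
\end{proof}

\subsection{Upper bound}

We may assume $\delta\in(0,1)$. Let $M_0$ be the scale in $[2h_t,4h_t)$. Choose $\epsilon$ small, with $(1-\epsilon)(1+\delta)^3>1$. At scale $M_0$ there are at most $t^{1/3}$ blocks, so Proposition \ref{prop:peak} for $X$ and $-X$ gives
\[
\Pt\big((1+\delta)h_t\le\|X\|\le M_0\big)\le2t^{1/3}\big(t^{-(1-\epsilon)(1+\delta)^3/3}+t^{-8}\big)\to0 .
\]
For a scale $M\in[2M_0,t^{0.47}]$, the choice $h=M/2\ge2h_t$ gives $\Pt(M/2\le\|X\|\le M)\le t^{-1}$. There are $O(\ln t)$ such scales. Finally, $\Pt(\|X\|>t^{0.46})\to0$ by Theorem \ref{thm:old}. Hence $\Pt(\|X\|>(1+\delta)h_t)\to0$.

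\subsection{Lower bound}

Let $M=M_0$, $h=(1-\delta)h_t$, $a=\epsilon M$ and $h'=h+3a$. Here $\epsilon$ is small in terms of $\delta$, and in particular $h'\le M$. Choose $T$ and $\varphi$ as in \eqref{chi} with $\mathcal I_T(\varphi)\le\chi+\epsilon$. Within distance $t/\ln t$ of time $t/2$, choose $N'=t^{1/3-o(1)}$ disjoint windows, each of $\lceil T/\sigma^2\rceil$ blocks.

Let $J$ be one of these windows, with left end $\alpha$. Put $f(\alpha+s)=h'\varphi(\sigma^2s/h'^2)$, extended by zero. By Lemma \ref{lem:asym} and \eqref{ht},
\[
\Psi(f)\le\frac{\chi+\epsilon}{\chi}\Big(\frac{h'}{h_t}\Big)^3\,\frac{\ln t}{3}+o(\ln t).
\]
Fix $\eta\in(0,\epsilon)$. After diffusive rescaling by $M$, the paths $f$ stay in a compact family. By the support theorem, the bridge on $J$ therefore satisfies $\|B-f\|\le\eta M$ with probability at least $c(\eta,\varphi)>0$. On this event,
\[
\max B\ge h+2a,\qquad \|B\|\le2M,\qquad \Psi(B)\le\Psi(f)+C(T)\eta\lambda .
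\]
The normalising constant of $\bar\mu_J$ is at most $1$, and $(1-\delta)^3<1-\delta$. Choosing first $\epsilon$ and then $\eta$ small, we get
\[
\bar\mu_J(\max B\ge h+2a)\ge t^{-(1-\delta)/3}.
\]

Let $E_J$ be the event that no block outside $J$ and within $\ln t$ blocks of it is $a$-high for $-X$. On $E_J$ we have $\theta_J(-X,a)=o(1)$. By Proposition \ref{prop:peak}, $\Pt(\|X\|\le M,\ E_J^c)\to0$ uniformly in $J$. For $g$ in $E_J$ with $\|g\|\le M$, Proposition \ref{prop:local}(b) gives
\[
\Pt(\max\nolimits_JX\ge h\mid g)\ge p\,\Pt(\cR\mid g),\qquad p=t^{-(1-\delta)/3-o(1)}.
\]
The events $\{\max_JX\ge h,\ \|X\|_{J^c}<h\}$ are disjoint for different $J$. Together with \eqref{reg}, this shows that
\[
1\ge p\sum_J\Pt\big(\cR,\ E_J,\ \|X\|<h\big)\ge pN'\big(\Pt(\|X\|<h)-o(1)\big).
\]
Since $pN'\to\infty$, we conclude that $\Pt(\|X\|<(1-\delta)h_t)\to0$. This completes the proof of Theorem \ref{thm:main}.\qed

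\section{Proof of Theorem \ref{thm:initial}}\label{s:initial}

Let $M$ be the scale in $[t^{1/3}\ln t,2t^{1/3}\ln t)$. Then $I_1\supset[0,t^{2/3}\ln t]$, and $\Pt(\|X\|\le M)\to1$ by Theorem \ref{thm:main}. Put $w=t^{1/3-1/50}$ and $z=3w$.

If $\max_{I_1}B\ge5w$, then $I_1$ contains two points with $W\ge2w$ at which $B-z$ has opposite signs, one of them being time $0$. So block $1$ is not glued. Since $Mq_1\ge t^{1/6}$, Lemma \ref{lem:glue} gives
\[
\mu\big(\|B\|\le2M,\ \max\nolimits_{I_1}B\ge5w\big)\le\exp\big\{t^{0.04}\,\plog-t^{1/6-0.12}/\plog\big\}\le e^{-t^{0.04}}.
\]
At this scale, the factor in Proposition \ref{prop:global} is at most $e^{\plog}$, and its radius is at most $t^{1/6}\,\plog$. As $w=o(t^{0.32})$, it follows that $\Pt(\max_{I_1}X>t^{0.32})\to0$. The same holds for $-X$.\qed

\begin{thebibliography}{DGRS12}

\bibitem[ABB05]{ABB05} L. Anton, R. A. Blythe and A. J. Bray. Spatial fluctuations of a surviving particle in the trapping reaction. {\em J. Phys. A} 38, 2005. arXiv:cond-mat/0408584.

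\bibitem[ADS17]{ADS17} S. Athreya, A. Drewitz and R. Sun. Subdiffusivity of a random walk among a Poisson system of moving traps on $\Z$. {\em Math. Phys. Anal. Geom.} 20:1, 2017. Numbering as in arXiv:1603.01709.

\bibitem[ADS19]{ADS19} S. Athreya, A. Drewitz and R. Sun. Random walk among mobile/immobile traps: a short review. In {\em Sojourns in Probability Theory and Statistical Physics III}, 1--22, Springer, 2019.

\bibitem[ADS24]{ADS24} S. Athreya, A. Drewitz and R. Sun. An invariance principle for a random walk among moving traps via thermodynamic formalism. arXiv:2401.10179.

\bibitem[CP20]{CP20} O. Cohen-Alloro and R. Peled. Rarity of extremal edges in random surfaces and other theoretical applications of cluster algorithms. {\em Ann. Appl. Probab.} 30, 2020.

\bibitem[DGRS12]{DGRS12} A. Drewitz, J. G\"artner, A. F. Ram\'irez and R. Sun. Survival probability of a random walk among a Poisson system of moving traps. {\em Springer Proc. Math.} 11:119--158, 2012.

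\bibitem[D69]{D69} F. J. Dyson. Existence of a phase-transition in a one-dimensional Ising ferromagnet. {\em Comm. Math. Phys.} 12:91--107, 1969.

\bibitem[ES88]{ES88} R. G. Edwards and A. D. Sokal. Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm. {\em Phys. Rev. D} 38:2009--2012, 1988.

\bibitem[H04]{H04} G. Harg\'e. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. {\em Probab. Theory Related Fields} 130:415--440, 2004.

\bibitem[J26]{J26} P. R. Jain. Annealed survival probability of random walk in an inhomogeneous Poisson environment of mobile traps. arXiv:2609.04722.

\bibitem[KMT76]{KMT76} J. Koml\'os, P. Major and G. Tusn\'ady. An approximation of partial sums of independent RV's, and the sample DF. II. {\em Z. Wahrsch. Verw. Gebiete} 34:33--58, 1976.

\bibitem[LL10]{LL10} G. F. Lawler and V. Limic. {\em Random Walk: A Modern Introduction}. Cambridge University Press, 2010.

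\bibitem[NS86]{NS86} C. M. Newman and L. S. Schulman. One dimensional $1/|j-i|^s$ percolation models: the existence of a transition for $s\le2$. {\em Comm. Math. Phys.} 104:547--571, 1986.

\bibitem[\"O19]{O19} M. \"Oz. Subdiffusivity of Brownian motion among a Poissonian field of moving traps. {\em ALEA} 16, 2019. arXiv:1709.07618.

\bibitem[Pe75]{Pe75} V. V. Petrov. {\em Sums of Independent Random Variables}. Springer, 1975.

\bibitem[Pr74]{Pr74} C. J. Preston. A generalization of the FKG inequalities. {\em Comm. Math. Phys.} 36:233--241, 1974.

\bibitem[S90]{S90} U. Schmock. Convergence of the normalized one-dimensional Wiener sausage path measures to a mixture of Brownian taboo processes. {\em Stochastics Stochastics Rep.} 29:171--183, 1990.

\bibitem[Se24]{Se24} M. Sellke. Almost quartic lower bound for the Fr\"ohlich polaron's effective mass via Gaussian domination. {\em Duke Math. J.} 173, 2024.

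\bibitem[S03]{S03} S. Sethuraman. Conditional survival distributions of Brownian trajectories in a one dimensional Poissonian environment. {\em Stochastic Process. Appl.} 103:169--209, 2003.

\bibitem[Sh05]{Sh05} S. Sheffield. {\em Random Surfaces}. Ast\'erisque 304, 2005.

\end{thebibliography}
\end{document}
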